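\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}\newcommand{\X}{\mathcal X}
\newcommand{\cL}{\mathcal L}\newcommand{\cC}{\mathcal C}
\newcommand{\D}{\mathfrak D}\newcommand{\sL}{\mathsf L}
\newcommand{\pa}{\partial}\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}\newcommand{\hO}{\widehat\Omega}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\res}{res}\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Th}{Th}\DeclareMathOperator{\age}{age}
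\DeclareMathOperator{\rk}{rk}
\newcommand{\NS}{\mathrm{NS}}

\title{\bf T-Duality, Quasi-Siegel Modular Forms and Gromov-Witten Theory of Abelian Fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We first express the non-holomorphic completions of the Gromov-Witten classes of a smooth Abelian fibration over an orbifold as integrals of theta forms. From this we prove T-duality in all genera and curve classes: an Abelian scheme and its dual have the same completed theory, after inverting the K\"ahler class and Fourier transforming the twisted sectors. We also prove that the potentials are quasi-modular on the whole Hermitian symmetric domain of fiberwise K\"ahler classes. This covers all quotients of Abelian varieties by finite groups, and produces quasi-Siegel modular forms of every genus.
\end{abstract}

\setcounter{tocdepth}{2}\tableofcontents

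\section{Introduction}

Mirror symmetry predicts that a Gromov-Witten (GW) potential, after a non-holomorphic correction, extends over a global K\"ahler moduli space, and that the varieties at different cusps of this space share one potential \cite{BCOV,ABK}. When the moduli space is locally symmetric, the potential should therefore be a quasi-modular form. This is the Modularity Conjecture for Calabi-Yau (CY) manifolds and their orbifold quotients, see \cite{IMRS}.

With one modular parameter the conjecture is known for elliptic curves \cite{Di,KZ,OkP,OP1} and their quotients \cite{MR,MRS,SZ}, among others. With several parameters, results have come one geometry at a time. Ruan, Zhang and Zhou \cite{RZZ} built a ring of genus two quasi-Siegel modular forms and applied it to a toric CY threefold. Genus two Siegel forms also arise from explicit evaluations for $K3\times E$ \cite{OP1} and the banana manifold \cite{Bry}. Quasi-modularity in several variables is conjectured for Enriques and bielliptic surfaces in \cite{OW}, and for powers of the universal Abelian variety in \cite{Ob}.

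This paper proves both predictions, modularity and the equality of potentials at different cusps, for a class of targets of arbitrary dimension. In the first part we prove an integral formula for their completed GW classes. In the second we derive from it T-duality and quasi-modularity in several variables.

\subsection{Completed GW classes of Abelian fibrations}

Let $B$ be a connected, smooth, separated Deligne-Mumford stack over $\C$ with quasi-projective coarse space, and let $\A\to B$ be a polarizable Abelian scheme of relative dimension $h$. An \emph{Abelian fibration} is an $\A$-torsor $\pi:X\to B$ induced from a torsor under some $\A[m_0]$. It is a flat bundle of real tori. Examples are Kuga fiber varieties and the orbifolds $[(A\times B')/G]\to[B'/G]$, where a finite group $G$ acts on an Abelian variety $A$ and on a smooth projective variety $B'$.

Let $\Lambda$ be the local system of first homology groups, $T$ the Lie algebra bundle and $\lambda=c_1(T^*)$. Let $\NS$ be the $\Q$-space of flat alternating forms of type $(1,1)$ on $\Lambda_\Q$. The K\"ahler domain is
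\[
\D=\{\tau\in\NS_\C\mid Y:=\mathrm{Im}\,\tau>0\}.
\]
By the flat structure, each $\tau$ is a closed two-form on $X$.

The fiber of the map of inertia stacks $IX\to IB$ over $(b,\sigma)$ is the fixed locus $X_b^\sigma$, a union of tori with lattice $\Lambda^\sigma$. The cohomology $H^*(IX)$ is computed by translation invariant forms, so flat linear operations on the fibers act on it. One of them is
\[
\sL=\tfrac1{4\pi}\times(\text{the fiberwise dual Lefschetz operator of }Y).
\]
It is self-adjoint, nilpotent and linear in $Y^{-1}$.

For $n\ge1$ let $M=\overline M_{g,n}(B,\beta)$ be the stack of twisted stable maps, with the marked gerbes trivialized \cite{AGV}. For $\alpha_i\in H^*(IX)$ define, in the Borel-Moore homology of $M$,
\[
\Omega_{g,n,\beta}(\alpha_1,\dots,\alpha_n;\tau)=\sum_{\pi_*\tilde\beta=\beta}e^{2\pi i\int_{\tilde\beta}\tau}\;\pi_*\Big([\overline M_{g,n}(X,\tilde\beta)]^{\rm vir}\cap\prod_i\mathrm{ev}_i^*\alpha_i\Big).
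\]
For projective $B$, descendant potentials of $X$ are obtained by integrating $\psi$-classes against these series. Let $\iota:M^{(k)}\to M$ parametrize maps with $k$ distinct ordered nodes with ordered branches, and give it the class $\iota^![M]^{\rm vir}$. Sections of $X$ over the curves normalized at these nodes define series $\Omega^{(k)}$, with two more insertions at each node.

\begin{dfn}\label{dfn}
Let $\Delta$ be the diagonal class in the fiber of $IX$ at a node, with $\sL$ acting on its first factor. The \emph{completed GW class} is the finite sum
\[
\hO_{g,n,\beta}(\alpha_1,\dots,\alpha_n;\tau)=\sum_{k\ge0}\frac1{2^kk!}\,\iota_*\Omega^{(k)}\Big(\bigotimes_{i=1}^n e^{-\psi_i\sL}\alpha_i\otimes\bigotimes_{e=1}^k\frac{1-e^{-(\psi_e'+\psi_e'')\sL}}{\psi_e'+\psi_e''}\Delta;\ \tau\Big),
\]
where the $\psi$-classes are those of the coarse curves.
\end{dfn}

This is the graph sum for Givental's action \cite{Gi} of $R(z)=e^{z\sL}$. It is a polynomial in $Y^{-1}$ with constant term $\Omega$ and linear term
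\begin{equation}\label{hae}
\tfrac12\,\iota_*\Omega^{(1)}(\alpha_1,\dots,\alpha_n,\sL\Delta)-\sum_i\psi_i\,\Omega(\alpha_1,\dots,\sL\alpha_i,\dots,\alpha_n).
\end{equation}

\begin{thm}[Theorem \ref{integral}, Proposition \ref{theta}]\label{A}
The series $\Omega_{g,n,\beta}$ converge on $\D$. On each subvariety of $M$, the completed class is given by integrating an explicit theta form $\Theta$ over the open part where the curve has constant topological type. There are no boundary terms.
\end{thm}

\subsection{T-duality and modularity}

Let $\A^\vee$ be the dual Abelian scheme, with local system $\Lambda^*$. We also regard $\tau$ as the map $v\mapsto\tau(v,\cdot)$ from $\Lambda_\C$ to $\Lambda^*_\C$, and write $\tau^{-1}$ for the form on $\Lambda_\C^*$ with $\tau^{-1}(\tau v,\tau v')=\tau(v,v')$. Then $-\tau^{-1}$ lies in the K\"ahler domain of $\A^\vee$. Let $\det_\sigma\tau$ be the determinant of $\tau:\Lambda^\sigma_\C\to(\Lambda^*_\C)^\sigma$ in positively oriented integral bases, and put $\det=\det_1$.

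The groups $\pi_0(\A^\sigma)$ and $\pi_0((\A^\vee)^\sigma)$ are dual under the linking pairing recalled in Appendix \ref{appB}. Let $\mathcal F$ be the unitary Fourier transform with kernel $|\pi_0|^{-1/2}e^{-2\pi i\la c',c\ra}$. Define $\Phi_\tau:H^*(I\A^\vee)\to H^*(I\A)$ on the sector $\sigma$ by
\[
\Phi_\tau=e^{\pi i\age(\sigma|T)}\Big(\frac{\det(\tau/i)}{\det_\sigma(\tau/i)}\Big)^{1/2}\,\mathcal F\circ\tau^*,
\]
where the square root is positive at $\tau=iY$. If $B$ is a variety, then $\Phi_\tau=\tau^*$.

\begin{thm}[T-duality, Section \ref{secT}]\label{B}
For all $g$, $n\ge1$ and $\beta$,
\[
\hO^{\A^\vee}_{g,n,\beta}(\alpha_1,\dots,\alpha_n;-\tau^{-1})=e^{\pi i\lambda\cdot\beta}\,(\det\tau)^{g-1}\;\hO^{\A}_{g,n,\beta}(\Phi_\tau\alpha_1,\dots,\Phi_\tau\alpha_n;\tau).
\]
\end{thm}

Consider the group of flat automorphisms of $\Lambda^*_\Q\oplus\Lambda_\Q$ that preserve the Hodge structure and the split quadratic form. It is familiar from derived equivalences of Abelian schemes \cite{Po,GLO}. Let $\mathbf G$ be the derived group of its identity component. By the classification of algebras with positive involution, $\mathbf G(\R)$ is a product of groups $\mathrm{Sp}_{2k}(\R)$, $\mathrm{SU}(k,k)$, $\mathrm{SO}^*(4k)$, and $\D$ is its Hermitian symmetric domain. We write $\gamma\tau=(\mathsf a\tau+\mathsf b)(\mathsf c\tau+\mathsf d)^{-1}$ and $j=\mathsf c\tau+\mathsf d$. The operator $j$ acts on $\Lambda_\C=T\oplus\bar T$ and preserves both summands. On the sector $\sigma$ put $J=\det(j|T/T^\sigma)\,j^*$.

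\begin{thm}[Modularity, Section \ref{secM}]\label{C}
For every Abelian fibration there is an arithmetic subgroup $\Gamma\subset\mathbf G(\Q)$, independent of $g,n,\beta$, such that
\[
\hO_{g,n,\beta}(\alpha_1,\dots,\alpha_n;\gamma\tau)=\det(j|T)^{2g-2}\;\hO_{g,n,\beta}(J\alpha_1,\dots,J\alpha_n;\tau),\qquad\gamma\in\Gamma.
\]
Thus $\Omega_{g,n,\beta}$ is a vector-valued quasi-modular form on $\D$: it is the constant term of a polynomial in $Y^{-1}$ with holomorphic coefficients that obeys the modular transformation law. Its holomorphic anomaly is \eqref{hae}.
\end{thm}

Both theorems remain true with any algebraic cycle on $M$ in place of $[M]^{\rm vir}$. In Section \ref{secApp} we deduce Oberdieck's Siegel quasi-modularity conjecture in cohomology, and the quasi-modularity of every orbifold $[A/G]$. For the compact CY threefold $[E^3/\mu_3]$ we obtain Hermitian quasi-modular forms in nine variables, in every genus. We do not treat Chow groups, singular fibers of infinite monodromy, or the gerbes dual to non-trivial torsors.

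T-duality of flat sigma models is classical in physics \cite{GPR}, including the Fourier transform of twisted sectors \cite{LMN} and the group $\mathrm{SU}(3,3)$ for $[E^3/\mu_3]$ \cite{FFS}. The idea that the anomaly comes from the boundary of the moduli of curves is due to \cite{BCOV}. Completions by quantized operators appear in \cite{MR}, and the shape of \eqref{hae} was found in \cite{OP1,OP2,Ob}. Our $\Theta$ is a variant of the Kudla-Millson form \cite{KM}, whose relation to Mathai-Quillen forms is explained in \cite{Ga1,Br}. Greer and Lian \cite{GL} applied Kudla-Millson theory to maps from elliptic curves to Abelian varieties. Partial Poisson summation at a cusp is used in \cite{Bo,FM}, and boundary corrections to special cycles are studied in \cite{Gr,Ga2,EGT,GT}. The main new step here is the exact comparison of $\Theta$ with the virtual class along all boundary strata at once, with insertions and twisted sectors.

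\subsection*{Organization of the paper}

Section \ref{sec2} reviews Hodge theory over curves and Thom forms. Section \ref{sec3} proves the integral formula. Section \ref{sec4} proves T-duality and modularity and gives applications. Computations with periods and lattices are collected in Appendices \ref{appA} and \ref{appB}.

\section{Review on Hodge theory and Thom forms}\label{sec2}

\subsection{Abelian schemes over curves}

Let $C$ be a smooth proper twisted curve with a map to $B$. We omit pull-backs from the notation. The spaces $V=H^1(C,\Lambda_\R)$ and $V^*=H^1(C,\Lambda^*_\R)$ are dual under $\la m,x\ra=\int_Cm\wedge x$. An alternating form $\tau$ on $\Lambda$ gives a symmetric form $\tau(x,x')=\int_C\tau(x\wedge x')$ on $V$, and $\tau^{-1}$ gives the inverse form on $V^*$.

\begin{thm}[Deligne, Zucker \cite{Zu}]\label{hodge}
One has $H^0(C,T)=H^0(C,\Lambda_\R)$. The spaces $V,V^*$ carry Hodge structures that are functorial in $\A$ and polarized by $Y$. Write $V=V^+\oplus V^-$, where $V^+$ is the real part of middle Hodge type and $V^-$ that of the two outer types, and similarly for $V^*$. Then $V^+\perp V^-$ for every $\tau\in\NS_\C$, the form $\pm Y$ is positive on $V^\pm$, and $\alpha\mapsto\alpha+\bar\alpha$ identifies $H^0(C,\omega_C\otimes T^*)$ with $V^{*-}$.
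\end{thm}

In particular $H(\alpha,\alpha')=-\int_CY^{-1}(\alpha\wedge\bar\alpha')$ is positive definite, and the form
\[
Z=\tau|_{V^+}\oplus\bar\tau|_{V^-}
\]
has positive definite imaginary part.

\subsection{Mathai-Quillen forms}

Let $N$ be a holomorphic vector bundle and $H$ a Hermitian metric on $F=N^*$. For a holomorphic frame $\alpha_a$ of $F$, introduce complex variables $p_a$ and odd variables $\chi_a,\bar\chi_a$ that anticommute with one-forms. Extend the Dolbeault operators by $\pa\chi_a=p_a$, $\dbar\bar\chi_a=\bar p_a$ and $\dbar\chi_a=\pa\bar\chi_a=0$. For a smooth section $s$ of $N$ put
\[
\zeta=\sum\chi_a\alpha_a,\quad\eta=\zeta+\bar\zeta,\quad H(\zeta,\zeta)=\sum\chi_a\bar\chi_bH(\alpha_a,\alpha_b),\quad\la\eta,s\ra=\la\zeta,s\ra+\la\bar\zeta,\bar s\ra.
\]
We write the Mathai-Quillen form \cite{MQ} as
\begin{equation}\label{MQ}
s^*\Th(H)=\int dp\,d\chi\ \exp\big(2\pi i\,d\la\eta,s\ra+\pi\,\pa\dbar H(\zeta,\zeta)\big).
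\end{equation}
Here a positive volume form on the fibers of $N$ is chosen, the Berezin integral is normalized by $\int d\chi\,e^{-2\pi i\la\eta,ds\ra}=\mathrm{vol}(ds)$, and $dp$ is the dual Lebesgue measure. The product $dp\,d\chi$ depends neither on the volume form nor on the frame. The advantage of \eqref{MQ} is that the exponent is linear in $H$.

\begin{lem}\label{thom}
The form $\Th(H)$ is closed, has fiber integral one, and is a polynomial in $s$ times $e^{-4\pi\|s\|^2}$. It differs from a Thom form with compact vertical support by the differential of a form with Gaussian decay. For a surjection $\tilde N\to N$, the fiber integral of $\Th(\tilde H)$ is $\Th(\tilde H|_F)$.
\end{lem}

\begin{proof}
The exponent is $d$-exact, and the part of $d$ acting on $\chi,\bar\chi$ is killed by the Berezin integral. So the form is closed. Its shape follows from the Gaussian integral in $p$. Integrating $e^{2\pi i\,d\la\eta,s\ra}$ over $s$ in a subbundle gives the delta functions of the restrictions of $\eta$ and $d\eta$ to that subbundle. This proves the last claim, and the case $N=0$ gives the fiber integral. Radial integration from infinity gives a primitive $\upsilon$ off the zero section with Gaussian decay. If $\varrho$ vanishes near the zero section and equals $1$ outside the unit ball, then $\Th(H)-d(\varrho\upsilon)$ has compact vertical support.
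\end{proof}

\section{GW classes as integrals of theta forms}\label{sec3}

A \emph{family} consists of a smooth variety $S$, a balanced twisted nodal curve $\cC\to S$ whose markings $P$ meet every connected component of every fiber, and a map $\cC\to B$. Every cycle on $M$ or $M^{(k)}$ is a rational combination of proper push-forwards of such $[S]$, and our classes commute with proper push-forward. We may therefore work over $S$, with $[S]$ in place of the virtual class. Let $S^\circ$ be the open set where the number of nodes is minimal. After blowing up, its complement is a normal crossing divisor.

Let $\X\to S$ be the product of the fixed loci $X^{\sigma_i}$ at the markings, and $\X^\circ$ its part over $S^\circ$. Pushing forward along the evaluation map, we regard $\Omega$ and $\hO$ as series with values in $H^*(\X)$.

\subsection{Stable maps as a zero locus}

Abelian varieties contain no rational curves, so a marked map to $X$ is stable exactly when its projection to $B$ is. We are thus counting sections of $X$ over the fibers of $\cC$. By Theorem \ref{hodge}, $T(-P)$ has no sections on these fibers. Hence
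\[
N=H^1(\cC_y,T(-P)),\qquad F=N^*=H^0(\cC_y,\omega(P)\otimes T^*)\qquad(y\in S)
\]
are vector bundles. For a point $a=(a_i)$ of $\X$, let $\cL_a$ be the set of homotopy classes of continuous sections $f$ with value $a_i$ at the $i$th marking. Such a class is determined by $x=[df]\in H^1(\cC_y,P;\Lambda_\R)$. Define $s(x)\in N$ by $\la\alpha,s(x)\ra=\int\alpha\wedge x$. The \emph{degree} $\nu\in\NS^*$ of $x$ is given by $\nu(\tau)=\int f^*\tau=\frac12\tau(x,x)$. The degrees lie in a lattice.

\begin{lem}\label{zero}
The sets $\cL_a$ form a complex manifold $\cL$, locally isomorphic to $\X$, on which $s$ is holomorphic. The zero scheme of $s$ is the moduli space of sections, and its virtual class is the localized Euler class of $s$.
\end{lem}

\begin{proof}
Local holomorphic sections with the prescribed values form a torsor under the quotient of $T(-P)$ by the sheaf of sections of $\Lambda$ vanishing on $P$. A homotopy class is a reduction of this torsor to $T(-P)$. By proper base change it extends uniquely to nearby fibers. The class of the reduction in $N$ is $[\dbar f]$, which is $s(x)$ up to a universal constant. Over any analytic base, a holomorphic section is a reduction together with a trivialization. Locally on the base a trivialization exists exactly when $s=0$, and it is unique since $H^0(T(-P))=0$. This identifies the schemes.

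The obstruction theory relative to $\X$ is $N[-1]$. By functoriality of virtual pull-back \cite{Ma}, the virtual class is the part of the expected dimension in $c(N)$ capped with the Segre class of the normal cone. The localized Euler class is given by the same formula, and is dual to the pull-back of the Thom class \cite[\S14.1, \S19.2]{Fu}.
\end{proof}

We describe $\cL$ near a point $y_0\in S$. Let $e$ run over the nodes and the markings of $\cC_{y_0}$. A node has a chart $z_1z_2=\tilde t_e$, and the smoothing parameter $t_e$ of the coarse curve is a power of $\tilde t_e$. For a marking put $t_e=\tilde t_e=0$. Let $\Sigma$ be the surface obtained by smoothing the nodes and deleting a disc around each marking. Each $e$ gives a circle in $\Sigma$, oriented counterclockwise in $z_1$ or around the marking. Let $\Lambda_e$ be the invariants of $\Lambda$ along this circle.

Put $V_P=H^1(\Sigma,\pa\Sigma;\Lambda_\R)$, with dual $V_P^*=H^1(\Sigma,\Lambda_\R^*)$. Let $w_e(x)$ and $\res_e\alpha$ be the periods of $x\in V_P$ and $\alpha\in V_P^*$ along the circle $e$. Define $\pd_e:\Lambda_{e,\R}\to V_P$ by $\la\alpha,\pd_eb\ra=\la\res_e\alpha,b\ra$, and set
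\[
W_\Z=\sum_e\pd_e\Lambda_e,\qquad W=W_\Z\otimes\R.
\]
All $w_e$ vanish on $W$. Choose the arguments of the $\tilde t_e$ in a bounded interval, and let $a_i$ denote flat local coordinates on $\X$. Then $\cL$ consists of the classes $x=x_0+\sum_i\pd_ia_i$, with $x_0$ in a coset of $H^1(\Sigma,\pa\Sigma;\Lambda)$ or in the empty set, subject to $w_e(x)=0$ wherever $t_e=0$. Indeed, the sections over a circle with zero real period retract onto the flat ones.

\begin{lem}[Gluing]\label{glue}
Suppose that some nodes persist over $S$, and let a tilde denote the data of the normalization at these nodes. Let $\widetilde\Th$ be a Thom form on $\tilde N$ and $\Th$ its fiber integral on $N$. Consider the map on $\tilde\X$ that replaces the two values at each node by their difference $b_e$. Over the identity components of the groups $\A^{\sigma_e}$, it pushes $\sum_{\tilde\cL}s^*\widetilde\Th$ forward to $\sum_{x\in\cL}s(x+\sum\pd_eb_e)^*\Th$, in each degree.
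\end{lem}

\begin{proof}
The space $\bigoplus_eT^{\sigma_e}=\ker(\tilde N\to N)$ acts on $\tilde\cL$ by moving both values at each node together. The section $s$ is equivariant, so the action is free. The orbits with given $b$ are the homotopy classes of sections with jumps $b_e$, that is, the classes $x+\sum\pd_eb_e$. Unfolding the integral along the orbits gives the claim.
\end{proof}

\subsection{Regularized metrics}

Put $\ell_e=-\frac1\pi\log|t_e|$. The following lemma is proved in Appendix \ref{appA}.

\begin{lem}\label{asym}
For holomorphic sections $\alpha,\alpha'$ of $F$ near $y_0$ and $x\in V_P$,
\begin{align}
H(\alpha,\alpha')&=\sum_e\ell_e\cdot iY^{-1}(\res_e\alpha,\overline{\res_e\alpha'})+H_0(\alpha,\alpha'),\label{H}\\
\la\alpha,x\ra&=-\sum_e\frac{\log t_e}{2\pi i}\la\res_e\alpha,w_e(x)\ra+(\text{holomorphic}),\label{per}
\end{align}
with $H_0$ smooth. Where $t_e=0$, formula \eqref{H} means that $H_0$ is the finite part of the divergent integral. Modulo $\tilde t_e$, the vector $\res_e\alpha$ lies in a holomorphic isotropic subbundle $T_e^*\subset\Lambda_{e,\C}^*$ which at $y_0$ is the Hodge subspace.
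\end{lem}

We now cut off the lengths $\ell_e$, working over a relatively compact open subset of $S$. Let $D^{(k)}\to S$ parametrize $k$ distinct ordered nodes with ordered branches, and let $S^{(k)}\to S$ be a tubular neighborhood of this immersion. A point of $S^{(k)}$ is a curve with $k$ thin necks. On $S^{(1)}$ the smoothing parameter is a section of a line bundle whose Chern class restricts to $-\psi'-\psi''$ on $D^{(1)}$. Choose a Hermitian metric on it, symmetric in the branches, and metrics on the tangent lines at the markings. Fix a smooth function $\varrho\ge0$ with $\varrho(v)=0$ for $v\le-1$ and $\varrho(v)=v$ for $v\ge1$. For necks and for markings respectively, put
\[
\ell'_e=\ell_e-\varrho\Big(\frac1\pi\log\frac\eps{\|t_e\|}\Big),\qquad\ell'_i=\frac1\pi\log\frac{\|\pa/\pa z_i\|}\eps.
\]
Near $t_e=0$ the first expression equals $\frac1\pi\log(\|t_e\|/\eps|t_e|)$, which is smooth and defines $\ell_e'$ also when $t_e\equiv0$.

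Replacing $\ell_e$ by $\ell_e'$ in \eqref{H} gives a smooth Hermitian form $H_\eps$ on $F$ that is independent of the local coordinates. Put $\varpi_e=-i\pa\dbar\ell'_e$. For a neck, $\varpi_e$ is the pull-back by $t_e$ of a Thom form supported in $\|t_e\|\le e^\pi\eps$. For a marking it represents $-\psi_i$. On a small neighborhood of $y_0$ and for small $\eps$, all the $\ell_e'$ are as large as we wish, and $\ell'_e\le\ell_e$.

At $y_0$, the common kernel of the $\res_e$ consists of the holomorphic forms on the normalization, and $H_0$ is positive on it. The other terms of $H_\eps$ are semipositive up to errors $O(\ell'_e|\tilde t_e|)$, which are small. So $H_\eps$ is positive definite for small $\eps$.

\subsection{Partial Poisson summation}

Let $U_\eps$ be the average, over fiberwise translations of $\X$, of
\[
\sum_{x\in\cL}e^{\pi i\tau(x,x)}\,s(x)^*\Th(H_\eps).
\]
Near $y_0$ we apply Poisson summation along $W_\Z$. Since $\tau(x,\pd_eb)=\tau(w_e,b)$, formula \eqref{MQ} gives
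\begin{equation}\label{sectors}
U_\eps=\sum_{x\in\cL/W_\Z}\ \sum_k\ \int dp\,d\chi\ \delta\big(d\eta|_W-\xi\big)\,e^{\mathcal S},\qquad\xi_e=k_e-\tau(w_e,\cdot),
\end{equation}
where
\[
\mathcal S=\pi i\tau(x,x)+2\pi i\,d\la\eta,x\ra+\pi\pa\dbar H_\eps(\zeta,\zeta).
\]
Here $\eta$ is viewed in $V_P^*\otimes\C$, and $k=(k_e)$ runs over the elements of $W_\Z^*\subset\bigoplus\Lambda_e^*$ that vanish at the markings. The delta function with complex argument means a translation of the Gaussian contour.

Call $e$ \emph{inactive} in a term of \eqref{sectors} if $k_e=w_e=0$. Markings are always inactive. Write $\zeta_e=\res_e\zeta$ and $\eta_e=\zeta_e+\bar\zeta_e$. Define $\widehat U_\eps$ by \eqref{sectors} with $\mathcal S$ replaced by
\begin{equation}\label{hatS}
\widehat{\mathcal S}=\mathcal S+\frac\pi2\sum_{e\text{ inactive}}\varpi_e\,Y^{-1}(\eta_e,\eta_e).
\end{equation}
The purpose of this correction is the following cancellation. Put $K_e=Y^{-1}(\zeta_e,\bar\zeta_e)$, $q_e=Y^{-1}(\zeta_e,\zeta_e)$ and $\bar q_e=Y^{-1}(\bar\zeta_e,\bar\zeta_e)$. For inactive $e$ the delta function imposes $\pa\zeta_e=-\dbar\bar\zeta_e$. As $Y^{-1}$ is flat and alternating, this gives
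\[
\pa K_e=-\tfrac12\dbar\bar q_e,\qquad\dbar K_e=-\tfrac12\pa q_e,\qquad\pa\dbar K_e=0.
\]
So the part of $\widehat{\mathcal S}$ that involves $\ell_e'$ is
\begin{equation}\label{cancel}
\pi i\,\pa\dbar(\ell'_eK_e)+\frac\pi2\varpi_e(2K_e+q_e+\bar q_e)=\frac\pi2\Big(\varpi_e(q_e+\bar q_e)+i\dbar\ell'_e\,\dbar\bar q_e-i\pa\ell_e'\,\pa q_e\Big).
\end{equation}
By Lemma \ref{asym}, $q_e$ is divisible by $\tilde t_e$. In particular \eqref{cancel} vanishes when $t_e\equiv0$.

Call a form on $\X^\circ$ \emph{tame} if, near every $y_0$, it is a finite sum of products of a form smooth on $\X$, some of the forms $d\log t_e,d\log\bar t_e$, and a function which is $O(\prod|t_e|^c)$. Here $c>0$, and the product is over the indices $e$ that occur. Each non-zero $t_e$ is a monomial times a unit, so tame forms are locally integrable. Their integrals over the boundary of a tube of radius $\rho$ around $\X\setminus\X^\circ$ tend to zero with $\rho$. Thus Stokes' theorem holds for a tame form with tame differential.

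\begin{prop}\label{estimate}
Near $y_0$, for small $\eps$ and $\tau$ in a compact set, the following hold.
\begin{enumerate}
\item The terms of $\widehat U_\eps$ are tame, with summable bounds independent of $\eps$. For fixed $\eps$ the same is true of $U_\eps$.
\item For fixed $\eps$ and $\nu$, the classes $x\in\cL+W$ of degree $\nu$ satisfy
\[
|x|+\sum_e\ell_e|w_e(x)|^2\le C\big(1+\|s(x)\|^2\big).
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1. Solving the constraint.} At $y_0$ the map $s$ is injective on $W$. Indeed, if $s(\sum\pd_eb_e)=0$, there is a holomorphic section of $T$ on the normalization with jumps and marked values $b_e$. It is flat by Theorem \ref{hodge}, so $\sum\pd_eb_e=0$. Hence $p\mapsto(p+\bar p)|_W$ maps $F$ onto $W^*$ near $y_0$. On the support of the delta function we can therefore write $(p,\bar p)$ as the sum of an element $p_0$ of the kernel, a smooth linear function of $\xi$, and a smooth nilpotent term. We choose the representatives $x$ at bounded distance from a fixed complement of $W$. The bounded remainder in $W$ only contributes a phase.

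\emph{Step 2. The Gaussian.} The non-nilpotent part of $\widehat{\mathcal S}$ is
\[
\mathcal S_0=\pi i\tau(x,x)+2\pi i\la p+\bar p,x\ra-\pi H_\eps(p,p).
\]
Decompose $\xi_e=\xi_e'+\xi_e''$ along $T_e^*\oplus\bar T_e^*$. Up to $O(|\tilde t_e||p|)$ we have $\res_ep=\xi_e'$ and $\res_e\bar p=\xi_e''$. By Lemma \ref{asym}, $\mathcal S_0$ is the sum of a bounded quadratic form in $(x,k,p_0)$ and the terms
\[
-\pi\ell'_e\cdot iY^{-1}(\xi'_e,\xi_e'')+\pi\ell_e\la\xi'_e-\xi''_e,w_e\ra.
\]
Since $\mathrm{Im}\,\xi_e=-Y(w_e,\cdot)$, the real part of such a term, in the Hodge norm, is
\[
-\frac\pi2\ell'_e\big(|\mathrm{Re}\,\xi_e|^2-|w_e|^2\big)-\pi\ell_e|w_e|^2\ \le\ -c\big(\ell'_e|k_e|^2+\ell_e|w_e|^2\big),
\]
where we used $\ell'_e\le\ell_e$.

Now restrict to $k=w=0$ at $y_0$. There $x$ lies in the space $V$ of the normalization, and $m=p_0+\bar p_0$ lies in $V^{*-}$. The substitution $m\mapsto m-2iY(x^-,\cdot)$ turns $\mathcal S_0$ into
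\begin{equation}\label{square}
\pi iZ(x,x)+\tfrac\pi2Y^{-1}(m,m),
\end{equation}
whose real part is negative definite. Extend this shift of contour smoothly in $y$ and linearly in $x$. The restriction to $k=w=0$ stays negative definite near $y_0$, uniformly in $\eps$. As all the $\ell'_e$ are large, we conclude that
\begin{equation}\label{main}
\mathrm{Re}\,\mathcal S_0\le-c\big(|x|^2+|k|^2+|p_0|^2\big)-c\sum_e\big(\ell'_e|k_e|^2+\ell_e|w_e|^2\big).
\end{equation}

\emph{Step 3. The nilpotent part.} In terms of smooth forms and $d\log t_e,d\log\bar t_e$, the forms $d\ell'_e$ and $\varpi_e$ have coefficients bounded uniformly in $\eps$. They involve logarithmic differentials only where $\ell_e'\ge\ell_e-C$. For inactive $e$, the coefficients of \eqref{cancel} are $O(|\tilde t_e|)$ times a polynomial in $p$. An active $e$ contributes powers of $\ell'_e$ and of $\ell_e|w_e|$, which \eqref{main} absorbs. It contributes logarithmic differentials only if $w_e\ne0$, or if $k_e\ne0$ and $\ell'_e\ge\ell_e-C$. Both $w_e$ and $k_e$ range over lattices, so in either case \eqref{main} supplies a factor $|t_e|^c$. Integrating over $p_0$ proves (1) for $\widehat U_\eps$. For fixed $\eps$ the correction in \eqref{hatS} is smooth, which gives (1) for $U_\eps$.

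\emph{Step 4. Fixed degree.} Take $\tau=iY$ and $k=0$. The integral of $e^{\mathcal S_0}$ over $p_0$ is then comparable to the integral of $\exp(-\pi Y(x,x)-4\pi\|s(x)\|^2)$ along $x+W$. Since $s$ is injective on $W$, this is comparable to the maximum of the integrand. So \eqref{main} bounds $|x\bmod W|^2+\sum\ell_e|w_e|^2$ by a constant multiple of $1+Y(x,x)+4\|s(x)\|^2$. This also shows that the series defining $U_\eps$ converges absolutely, which justifies \eqref{sectors}. The component of $x$ in $W$ is then bounded by \eqref{per} and the injectivity of $s$. This proves (2).
\end{proof}

\subsection{The integral formula}

Near a point of $S^\circ$ all the $t_e$ vanish identically.

\begin{dfn}
The \emph{theta form} $\Theta$ on $\X^\circ$ is the sum of the terms of $\widehat U_\eps$ in which every $e$ is inactive.
\end{dfn}

By \eqref{cancel} these terms do not depend on the functions $\ell_e'$, and by \eqref{main} the other terms tend to zero as the $\ell'_e$ grow. So $\Theta=\lim_{\eps\to0}\widehat U_\eps$. Locally we may also take the $\ell'_e$ to be constants tending to infinity, and then $\Theta=\lim U_\eps$. Lemmas \ref{thom} and \ref{glue} now show that
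\begin{equation}\label{factor}
\Theta\text{ is the contraction of the theta forms of the normalized components with the classes }\Delta.
\end{equation}

\begin{thm}\label{integral}
For every family, $\Omega$ converges absolutely on $\D$, the form $\Theta$ is locally integrable on $\X$, and
\[
\int_\X\hO\wedge\varphi=\int_{\X^\circ}\Theta\wedge\varphi
\]
for every closed form $\varphi$ on $\X$ with compact support.
\end{thm}

\begin{proof}
Cover the image in $S$ of the support of $\varphi$ by finitely many neighborhoods as above, and take $\eps$ small.

\emph{Step 1. A global formula for $\widehat U_\eps$.} Over $S^{(k)}$, adjoin to $\X$ a variable $b_e\in\Lambda_{e,\R}/\Lambda_e$ for each of the $k$ necks. Let $U^{(k)}_\eps$ be the average over translations in $a$ and $b$ of
\[
\sum_xe^{\pi i\tau(x,x)}\,s\Big(x+\sum_e\pd_eb_e\Big)^*\Th(H_\eps),
\]
where $x\in\cL$ has $w_e(x)=0$ at these necks. It consists of the terms of \eqref{sectors} in which these necks are inactive, multiplied by $\prod e^{-2\pi i\la\eta_e,db_e\ra}$ under the integral. The markings enter $\mathcal S$ through the same factor $e^{-2\pi i\la\eta_i,da_i\ra}$. In a symplectic basis one checks that
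\[
\sL\,e^{-2\pi i\la\eta_e,db_e\ra}=\tfrac\pi2Y^{-1}(\eta_e,\eta_e)\,e^{-2\pi i\la\eta_e,db_e\ra}.
\]
Expanding the product over inactive necks in $e^{\widehat{\mathcal S}}$ therefore gives
\begin{equation}\label{graph}
\widehat U_\eps=\prod_ie^{\varpi_i\sL_i}\sum_{k\ge0}\frac1{2^kk!}\,(S^{(k)}\to S)_*\Big(\prod_{e=1}^k\big(e^{\varpi_e\sL_e}-1\big)\,U^{(k)}_\eps\Big)\Big|_{b=0}.
\end{equation}

\emph{Step 2. Its class in a fixed degree.} Keep only the classes $x$ of degree $\nu$ and drop the factor $e^{2\pi i\nu(\tau)}$. Replace $\Th(H_\eps)$ by a Thom form with compact vertical support. By Lemma \ref{thom}, formula \eqref{per} and Proposition \ref{estimate}(2), this changes each $U^{(k)}_\eps$ by the differential of a tame form, and the change is itself tame. So the integrals against $\varphi$ are unchanged.

By Proposition \ref{estimate}(2) the new sums are locally finite, and their terms with $w_e\ne0$ vanish near $t_e=0$. They are thus smooth closed forms. By Lemma \ref{zero}, the sum for $k=0$ represents the coefficient $\Omega_\nu$. By Lemmas \ref{zero} and \ref{glue}, the $k$th sum represents, on any cycle in $D^{(k)}$, the push-forward of $\Omega^{(k)}_\nu$ under the difference map.

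Applying $\sL_e^r$ and restricting to $b_e=0$ is the same as pairing with $\sL^r[0]$, whose pull-back under the difference map is $\sL^r\Delta$. Moreover $\varpi_1\cdots\varpi_k$ is dual to $\iota^![S]$, and each further factor $\varpi_e$ restricts to $-\psi_e'-\psi_e''$. Hence \eqref{graph} represents the coefficient $\hO_\nu$ of Definition \ref{dfn}.

\emph{Step 3. Summing over degrees.} By Proposition \ref{estimate}(1), $\int U_\eps\wedge\varphi$ is continuous and periodic in $\mathrm{Re}\,\tau$. By Fubini's theorem and Step 2, its Fourier coefficients are $e^{-2\pi\nu(Y)}\int\Omega_\nu\wedge\varphi$. These are therefore bounded for each $Y$. The degrees of holomorphic sections are non-negative on the K\"ahler cone, so they satisfy $\nu(Y)\ge c|\nu|$. Using the bound at $Y/2$, we see that $\Omega$ converges absolutely.

The same argument applies to the normalized families, so $\hO$ converges as well. Comparing Fourier coefficients gives $\int\hO\wedge\varphi=\int\widehat U_\eps\wedge\varphi$ for all small $\eps$. Finally let $\eps\to0$, and apply dominated convergence using Proposition \ref{estimate}(1).
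\end{proof}

\section{T-duality, modularity and applications}\label{sec4}

By Theorem \ref{integral} it is enough to prove Theorems \ref{B} and \ref{C} for $\Theta$, pointwise on $S^\circ$. By \eqref{factor} we can then treat smooth connected curves and nodes separately.

\subsection{The theta form of a smooth curve}

Suppose that the fibers of $\cC$ are smooth and connected. Then $V=V_P/W$, and $\alpha\mapsto\alpha+\bar\alpha$ embeds $F$ as a real subbundle of $V_P^*$. There are exact sequences
\[
0\to V^{*-}\to F\to W^*\to0,\qquad0\to W\to N\to V^-\to0.
\]
Let $\mu$ be the image of $d\eta$ in $V_P^*/F=V^{*+}$. It is independent of $p$: it is the second fundamental form of $F$ applied to $\eta$. These constructions commute with homomorphisms of Abelian schemes, and hence with their complex linear combinations. Give $N$ the volume form determined by the lattice $W_\Z$ and the metric $-2Y$ on $V^-$.

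\begin{prop}\label{theta}
With $\vartheta_a(Z,\mu)=\sum_{x\in\cL_a/W_\Z}e^{\pi iZ(x,x)+2\pi i\la\mu,x\ra}$, one has
\[
\Theta=\int d\chi\ \exp\Big(-2\pi i\sum_i\la\eta_i,da_i\ra+\frac\pi2Y^{-1}(\mu,\mu)\Big)\,\vartheta_a(Z,\mu).
\]
\end{prop}

\begin{proof}
Take the $\ell'_i$ constant. The delta function forces $m=d\eta$ to lie in $V^*$, so $m=\mu+m^-$ with $m^-\in V^{*-}$ free. By \eqref{cancel} and Lemma \ref{bilinear}, the exponent is
\[
\pi i\tau(x,x)+2\pi i\la m,x\ra+\frac\pi2Y^{-1}(m,m)-2\pi i\sum_i\la\eta_i,da_i\ra.
\]
Complete the square in $m^-$ as in \eqref{square}. With our volume form the remaining Gaussian integral equals one.
\end{proof}

\subsection{T-duality}\label{secT}

\begin{proof}[Proof of Theorem \ref{B}]
We mark the data of $\A^\vee$ at $\tau^\vee=-\tau^{-1}$ by $\vee$.

\emph{Step 1. Poisson summation.} Let the curve be smooth and connected. Then $V^\vee=V^*$ and $Z^\vee=-Z^{-1}$. Substitute $\eta=-\tau\eta^\vee$, so that $\mu=-\tau\mu^\vee$ and $\la\eta_i,da_i\ra=\la\eta^\vee_i,\tau\,da_i\ra$. The Fourier transform of the summand of $\vartheta_a$, at $x'\in V^*$, is
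\[
\det(Z/i)^{-1/2}\exp\big(\pi iZ^\vee(x',x')+2\pi i\la\mu^\vee,x'\ra-\pi i\tau^{-1}(\mu,\mu)\big).
\]
As symmetric forms, $Y^\vee=\bar\tau^{-1}Y\tau^{-1}$. It follows that
\[
\tfrac\pi2Y^{-1}(\mu,\mu)-\pi i\tau^{-1}(\mu,\mu)=\tfrac\pi2(Y^\vee)^{-1}(\mu^\vee,\mu^\vee).
\]
Proposition \ref{theta} and Lemma \ref{poisson} now give
\begin{equation}\label{dual}
\Theta=E(\tau)^{-1}\,(\bar{\mathcal F}\circ\tau^*)^{\otimes n}\,\Theta^\vee,\qquad E(\tau)=\det(Z/i)^{1/2}\det(\tau|N).
\end{equation}
Here $\bar{\mathcal F}$ has the conjugate kernel, and $\det(\tau|N)$ is the Jacobian of $\tau:N\otimes_\R\C\to N^\vee\otimes_\R\C$ for the chosen volume forms.

\emph{Step 2. The factor $E$.} We have $\det(\tau|N)=\det(\tau|W)\det(\tau|V^-)/|\det(\tau|V^-)|$. So $E^2$ is a constant times $\det(\tau|V)\det(\tau|W)^2$, and $E$ is holomorphic. At $\tau=iY$ it equals $(-1)^{\rk N}|\det(Y|V)|^{1/2}\det(Y|W)$. By \eqref{torsion} and analytic continuation,
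\[
E(\tau)=(-1)^{\rk N}\det(\tau/i)^{g-1+n/2}\prod_i{\det}_{\sigma_i}(\tau/i)^{1/2}.
\]
Put $h_i=\dim T^{\sigma_i}$. The Riemann-Roch theorem for twisted curves \cite{AGV} gives
\[
\rk N=h(g-1)+\lambda\cdot\beta+\sum_i\big(\age(\sigma_i|T)+h_i\big).
\]
Pair \eqref{dual} with the classes $\mathcal F\tau^*\alpha_i$ along the fibers of $\X$. The two finite Fourier transforms cancel, and $\tau^*$ multiplies top forms by $\det_{\sigma_i}\tau=(-1)^{h_i}\det_{\sigma_i}(\tau/i)$. Together with $\det\tau=(-1)^h\det(\tau/i)$, this gives the formula of Theorem \ref{B} for $\Theta$.

\emph{Step 3. Nodes.} The two branches of a node lie in sectors $\sigma$ and $\sigma^{-1}$. Their linking pairings are opposite and their ages add up to $h-\dim T^\sigma$. Hence $\Phi_\tau$ multiplies the fiberwise Poincar\'e pairing by $\det\tau$. Equivalently, $(\Phi_\tau\otimes\Phi_\tau)\Delta^\vee=(\det\tau)\Delta$. The number $g-1$ is the sum of the $g_v-1$ over the components plus the number of nodes, and $\lambda\cdot\beta$ is additive. So \eqref{factor} extends the formula to nodal curves, and Theorem \ref{integral} finishes the proof.
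\end{proof}

\subsection{Modularity}\label{secM}

We use the following case of the theta transformation law \cite[Ch.~II, V]{Ig}. Let $L\subset V$ be a lattice, $r\ge1$ an integer, and $\vartheta(Z,\mu)$ the theta series of a coset of $L$ in $r^{-1}L$. Let $\gamma$ be a symplectic automorphism of $L^*\oplus L$, congruent to $1$ modulo $2r$, with lower row $(\mathsf c,\mathsf d)$. Then
\begin{equation}\label{igusa}
\vartheta\big(\gamma Z,(\mathsf cZ+\mathsf d)^{-t}\mu\big)=\kappa\det(\mathsf cZ+\mathsf d)^{1/2}\,e^{\pi i\la\mu,(\mathsf cZ+\mathsf d)^{-1}\mathsf c\mu\ra}\,\vartheta(Z,\mu),\qquad\kappa^{8r^2}=1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{C}]
\emph{Step 1. A uniform level.} Let $r$ be $m_0$ times a common multiple of the orders of the stabilizers of $B$. For a smooth connected curve, let $L\subset V$ and $L^\vee\subset V^*$ be the images of the relative cohomology groups with coefficients in $\Lambda$ and $\Lambda^*$. The torsion in the cohomology of the $i$th boundary circle is killed by the order of $\sigma_i$. Hence $rL^*\subset L^\vee\subset L^*$, and $\vartheta_a$ is a multiple of the theta series of a coset of $L$ in $r^{-1}L$.

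Let $\Gamma_1\subset\mathbf G(\Q)$ be the principal congruence subgroup of level $2r^2$ for $\Lambda^*\oplus\Lambda$. The cup product turns the split quadratic form into the standard symplectic form on $V^*\oplus V$. So $\gamma\in\Gamma_1$ acts symplectically on $L^*\oplus L$ and is congruent to $1$ modulo $2r$ there. It preserves the Hodge decomposition, whence $\gamma Z(\tau)=Z(\gamma\tau)$.

\emph{Step 2. The automorphy factor.} We have $\mathrm{Im}\,\gamma\tau=\bar j^{-t}Yj^{-1}$. In the formula of Proposition \ref{theta} for $\Theta(\gamma\tau)$, replace $\eta$ by $j^{-t}\eta$. Since $\bar j=j-2i\mathsf cY$, the change in $\frac\pi2Y^{-1}(\mu,\mu)$ cancels the exponential in \eqref{igusa}. We get
\[
\Theta(\gamma\tau)=\kappa\,E\cdot(j^{-1})^*\Theta(\tau),\qquad E=\det(\mathsf cZ+\mathsf d)^{1/2}\det(j|W)\frac{\det(j|V^-)}{|\det(j|V^-)|}.
\]
The operator $\mathsf cZ+\mathsf d$ is $j$ on $V^+$ and $\bar j$ on $V^-$. Therefore
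\[
E^2=\det(j|V_P)\det(j|W)=\det(j|\Lambda_\C)^{2g-2+n}\prod_i\det(j|\Lambda^{\sigma_i}_\C).
\]
The second equality is the multiplicativity of determinants in the cellular cochain complex of $(\Sigma,\pa\Sigma)$. The contributions of $H^0(\Sigma)$ and $H^2(\Sigma,\pa\Sigma)$ cancel, because invariants and coinvariants of a semisimple local system agree.

The formula for $\mathrm{Im}\,\gamma\tau$ shows that $\det(j|T^\sigma)/\det(j|\bar T^\sigma)$ has modulus one. Being holomorphic, this ratio is independent of $\tau$. It is then a character of the connected semisimple group $\mathbf G(\R)$, so it equals one. After changing the sign of $\kappa$ if necessary,
\[
E=\det(j|T)^{2g-2+n}\prod_i\det(j|T^{\sigma_i}).
\]

\emph{Step 3. Removing the multiplier.} This $E$ is a cocycle. So at a point of $\X$ where $\Theta$ is not identically zero in $\tau$, the multiplier $\kappa$ is a character of $\Gamma_1$ of order dividing $8r^2$. Let $\Gamma$ be the intersection of the kernels of all characters of such order. It has finite index because $\Gamma_1$ is finitely generated, and it does not depend on the curve.

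Pairing with the $\alpha_i$ produces the factors $\det(j|T^{\sigma_i})^{-2}$ and gives the stated law for smooth curves. Since $(J\otimes J)\Delta=\det(j|T)^2\Delta$, it extends to nodal curves by \eqref{factor}. Now apply Theorem \ref{integral}.
\end{proof}

\begin{ex}
For an elliptic curve and a point insertion, $\Omega_{1,1}$ has degree $-E_2(\tau)/24$. The term $k=1$ of Definition \ref{dfn} adds $1/(8\pi\,\mathrm{Im}\,\tau)$, and the correction at the marking vanishes. The sum is $-\frac1{24}(E_2-3/(\pi\,\mathrm{Im}\,\tau))$, which is modular of weight two. In higher genus, Theorem \ref{B} and \eqref{hae} recover the weights and the anomaly equation of \cite{OP1}.
\end{ex}

\subsection{Applications}\label{secApp}

Let $\mathcal P\to\A_h$ be the universal principally polarized Abelian variety, with polarization $\theta$, and let $X=\mathcal P^k$ be its $k$th fiber power. A point $\mathsf Z$ of the Siegel upper half space of genus $k$ gives a K\"ahler class $\mathsf Z\otimes\theta$. The group $\mathrm{GL}_k(\C)$ acts on insertions by fiberwise pull-back.

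\begin{cor}\label{siegel}
The family GW classes of $\mathcal P^k\to\A_h$, with values in $H^*(\overline M_{g,n}\times\A_h)$, are quasi-Siegel modular forms for $\mathrm{Sp}_{2k}(\Z)$ with anomaly \eqref{hae}. Explicitly,
\[
\hO(\alpha;\gamma\mathsf Z)=\det(\mathsf{cZ}+\mathsf d)^{h(2g-2)}\ \hO\big((\mathsf{cZ}+\mathsf d)^*\alpha;\mathsf Z\big).
\]
This proves Conjecture 3 of \cite{Ob} in cohomology.
\end{cor}

\begin{proof}
Pull back to a level cover $B$ of $\A_h$, which is injective on cohomology. Take $\beta=0$ and the fundamental cycle of $M=\overline M_{g,n}\times B$. The law for integral translations of $\mathsf Z$ is clear. The polarization identifies $X^\vee$ with $X$, and $\det\tau=(\det\mathsf Z)^{2h}$. So Theorem \ref{B} is the law for $\mathsf Z\mapsto-\mathsf Z^{-1}$. These transformations generate $\mathrm{Sp}_{2k}(\Z)$.
\end{proof}

For $k=2$ this connects with \cite{RZZ}. The matrix $\frac1{10}\pa_{\mathsf Z}\log\chi_{10}+(\mathsf Z-\bar{\mathsf Z})^{-1}$ transforms as a modular form. Write $\hO$ as a polynomial in it. The coefficients are unique, so they are meromorphic vector-valued modular forms. Thus $\Omega$ is a polynomial, with modular coefficients, in the quasi-modular generator $\pa_{\mathsf Z}\log\chi_{10}$ of that paper.

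Taking $B=BG$ in Theorems \ref{B} and \ref{C} gives the following.

\begin{cor}
Let a finite group $G$ act on an Abelian variety $A$. All descendant potentials of $[A/G]$, with arbitrary twisted insertions and in every genus, are quasi-modular on the domain of invariant complexified ample classes, for a single arithmetic group. If $G$ fixes the origin, the completed theories of $[A/G]$ and $[A^\vee/G]$ are identified by $\tau\mapsto-\tau^{-1}$ and $\Phi_\tau$.
\end{cor}

Potentials without insertions are included for $g\ge2$ by the dilaton equation. When $H^{2,0}(A)^G=0$, the domain is the whole untwisted complexified K\"ahler cone.

\begin{ex}
Let $E=\C/\Z[e^{2\pi i/3}]$ and $X=[E^3/\mu_3]$, with the scalar action. This CY threefold has $9$ untwisted and $27$ twisted K\"ahler parameters. Here $\D$ is the Hermitian upper half space of degree three and $\mathbf G(\R)=\mathrm{SU}(3,3)$. Expand the genus $g$ potential in the twisted parameters. For $2g-2+n>0$, the coefficient of each monomial of degree $n$ is a Hermitian quasi-modular form of weight $2g-2+n$.
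\end{ex}

\begin{ex}
For a bielliptic surface, $\D$ is a product of two upper half planes. We obtain quasi-modularity of all GW classes jointly in both variables, as predicted in \cite{OW}, although we do not determine the level. Quasi-modularity results for numerical invariants of these surfaces were proved in \cite{Bl}.
\end{ex}

\begin{ex}
Let $X_*$ and $X^*$ be the cocharacter and character lattices of a reductive group with Weyl group $\mathsf W$, and let $E$ be any elliptic curve. The orbifolds $[E\otimes X_*/\mathsf W]$ and $[E\otimes X^*/\mathsf W]$ belong to Langlands dual groups, and their completed GW theories agree in all genera under $\tau\mapsto-\tau^{-1}$. For $\mathrm{SL}_k$ and $\mathrm{PGL}_k$ the coarse spaces are $\mathbb P^{k-1}$ and $\mathbb P^{k-1}/E[k]$.
\end{ex}

\appendix

\section{Periods and $L^2$ norms}\label{appA}

\begin{proof}[Proof of Lemma \ref{asym}]
Extend the map to $B$ equivariantly from $\{z_1z_2=\tilde t_e\}$ to the ambient polydisc. Write $\alpha=A(z_1,z_2,y)\,dz_1/z_1$, with $A$ an equivariant holomorphic section of $T^*$. In a flat frame of $\Lambda^*$, the restriction of $A$ to the curve is
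\[
A_0+\sum_{r>0}\big(A'_rz_1^r+A''_rz_2^r\big),
\]
with coefficients holomorphic in $y$ and $A_0\equiv A(0,0,y)$ modulo $\tilde t_e$. The period $\res_e\alpha$ is a constant multiple of $A_0$. We may thus take for $T_e^*$ the invariant part of $T^*$ at $(0,0,y)$.

The form $Y^{-1}$ is constant in this frame, so different Laurent modes are orthogonal on the annulus. The constant mode gives the term of \eqref{H} with $\ell_e$. The other modes have norms proportional to $(1-|\tilde t_e|^{2r})/r$ and give a smooth contribution, as does the complement of the necks. Markings are treated in the same way.

Finally, $\la\alpha,x\ra$ is the period of $\alpha$ over a cycle that crosses the neck $e$ with coefficient $w_e(x)$. Integrating the expansion across the neck gives \eqref{per}.
\end{proof}

\begin{lem}\label{bilinear}
For a family of smooth curves, with $H_0$ defined by holomorphic coordinates at the markings, one has $\pa\dbar H_0(\zeta,\zeta)=\frac12Y^{-1}(d\eta,d\eta)$ wherever $d\eta|_W=0$.
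\end{lem}

\begin{proof}
Let $\Sigma$ be the real oriented blow-up of the curve at the markings. Consider closed $\Lambda^*_\C$-valued one-forms whose restriction to each boundary circle is an invariant vector times $d\arg z$, modulo differentials of functions that vanish on the boundary. They form a local system $\mathcal U$, with the flat symmetric pairing $(\phi,\phi')=\int Y^{-1}(\phi\wedge\phi')$.

Suppose that $\alpha$ is closed, and meromorphic with simple poles near the markings. With cut-off functions $\varrho_i$ equal to one near the markings, put
\[
\alpha^\flat=\alpha-\sum_id\Big(\varrho_i\,\res_i\alpha\,\frac{\log|z_i|}{2\pi i}\Big)\in\mathcal U.
\]
Apply Stokes' theorem on $\{|z_i|>\rho\}$. The boundary terms are multiples of $\log\rho$. For $\alpha\wedge\bar\alpha'$ they make up the divergence in \eqref{H}, and for $\alpha\wedge\alpha'$ they cancel. Hence
\[
H_0(\alpha,\alpha')=-\big(\alpha^\flat,\overline{\alpha'^\flat}\big),\qquad(\alpha^\flat,\alpha'^\flat)=\int Y^{-1}(\alpha\wedge\alpha').
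\]

Now let $\alpha,\alpha'$ be holomorphic sections of $F$. Lift a holomorphic vector field on $S$ to a $(1,0)$ vector field $v$ with $v(z_i)=0$ near the markings. The flat connection of $\mathcal U$ is given by Lie derivatives. On the fibers $L_{\bar v}\alpha'=0$, so $\alpha'^\flat$ is a holomorphic section of $\mathcal U$. The $(0,1)$ part of $L_v\alpha'$ is $-\alpha'([v,\pa_{\bar z}])\,d\bar z$, which takes values in the isotropic subspace $T^*$. Therefore $Y^{-1}(\alpha\wedge L_v\alpha')=0$, and $(\alpha^\flat,\alpha'^\flat)=(\alpha^\flat,\nabla\alpha'^\flat)=0$.

It follows that $(\zeta^\flat,\pa\zeta^\flat)=0$, and applying $\pa$ gives $(\pa\zeta^\flat,\pa\zeta^\flat)=0$. Thus
\[
\pa\dbar H_0(\zeta,\zeta)=(\pa\zeta^\flat,\dbar\bar\zeta^\flat)=\tfrac12(d\eta^\flat,d\eta^\flat).
\]
On classes with no boundary periods, the pairing factors through the form $Y^{-1}$ on $V^*$.
\end{proof}

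\section{Poisson summation with twisted sectors}\label{appB}

Let $X=\A$, let the curve be smooth and connected, and put $\mathbb T=\Lambda_\R/\Lambda$. Homotopy classes of sections of $\mathbb T$ are identified with $H^1(\Lambda)$ by the natural map that refines $f\mapsto[df]$. On a boundary circle this identifies $\pi_0(\A^\sigma)$ with the torsion in $H^1(S^1,\Lambda)$. The group $H^1(S^1,\Lambda^*)$ is Pontryagin dual to $H^0(S^1,\mathbb T)=\A^\sigma$. Restricting this duality to torsion defines the perfect \emph{linking pairing} $\la c',c\ra\in\Q/\Z$.

Put $\Pi=\prod_i\pi_0(\A^{\sigma_i})$. For $a$ in the component $c\in\Pi$ we have
\[
\cL_a/W_\Z=L_c:=\{x\in H^1(\Sigma,\Lambda)\mid x|_{\pa\Sigma}=c\}.
\]

\begin{lem}\label{poisson}
There are dual Haar measures on $V$ and $V^*$ such that, for every Schwartz function $f$ with Fourier transform $\hat f(x')=\int f(x)e^{-2\pi i\la x',x\ra}dx$,
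\[
\sum_{x\in L_c}f(x)=|\Pi|^{-1/2}\sum_{c'\in\Pi^\vee}e^{2\pi i\la c',c\ra}\sum_{x'\in L^\vee_{c'}}\hat f(x').
\]
With respect to these measures and the lattices $W_\Z,W_\Z^\vee$,
\begin{equation}\label{torsion}
|\det(Y|V)|\,\det(Y|W)^2=(\det Y)^{2g-2+n}\prod_i{\det}_{\sigma_i}Y.
\end{equation}
\end{lem}

\begin{proof}
By Poincar\'e-Lefschetz duality, the compact group $\mathcal K=H^1(\Sigma,\pa\Sigma;\mathbb T)$ has character group $H^1(\Sigma,\Lambda^*)$. Its identity component is $V_P/H^1(\Sigma,\pa\Sigma;\Lambda)$, and it has $\mathsf t=|H^2(\Sigma,\pa\Sigma;\Lambda)_{\rm tors}|$ components. The set $\cL_a$ is the preimage in $V_P$ of the coboundary of $a$ in $\mathcal K$.

Choose a Schwartz function $f_P$ on $V_P$ whose integral along $W$ is $f$, all measures being normalized by the lattices. Periodize $f_P$, extend it by zero to $\mathcal K$, and evaluate its Fourier series at the coboundary of $a$. This gives
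\[
\sum_{x\in\cL_a}f_P(x)=\frac1{\mathsf t}\sum_{x'\in H^1(\Sigma,\Lambda^*)}\hat f_P(x')\,e^{2\pi i\la x'|_{\pa\Sigma},\,a\ra}.
\]
Average over $a$ in the component $c$. Only the classes $x'$ with torsion boundary values survive. We obtain the stated formula for the measure on $V$ equal to $|\Pi|^{1/2}/\mathsf t$ times the quotient of the lattice measures.

Define the measure on $V^*$ in the same way from $\Lambda^*$. Apply the formula twice to a centered Gaussian. Since the finite Fourier transforms are unitary, Fourier inversion shows that the two measures are dual.

It suffices to prove \eqref{torsion} for integral $Y$. Then $Y:\Lambda\to\Lambda^*$ is injective with cokernel of order $\det Y$. Let $D_0$ be its determinant on $H^0(\Sigma)$. By duality this is also its determinant on the free part of $H^2(\Sigma,\pa\Sigma)$. The multiplicative Euler characteristic of the cokernel gives
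\[
|\det(Y|V_P)|=(\det Y)^{2g-2+n}\,D_0\,\mathsf t^\vee/\mathsf t.
\]
For our measures, $|\det(Y|V)|=(\mathsf t/\mathsf t^\vee)\,|\det(Y|V_P)|/\det(Y|W)$. Finally $D_0\det(Y|W)=\prod_i\det_{\sigma_i}Y$, because $W_\Z=H^0(\pa\Sigma,\Lambda)/H^0(\Sigma,\Lambda)$. These three identities give \eqref{torsion}.
\end{proof}

\end{document}
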